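\documentclass[12pt]{amsart}
\usepackage{amssymb,a4wide}
\renewcommand{\thesubsection}{\thesection(\roman{subsection})}
\numberwithin{equation}{section}
\newtheorem{Theorem}[equation]{Theorem}
\newtheorem{Proposition}[equation]{Proposition}
\newtheorem{Lemma}[equation]{Lemma}
\newtheorem{Corollary}[equation]{Corollary}
\newtheorem{Fact}[equation]{Fact}
\theoremstyle{remark}
\newtheorem{Remark}[equation]{Remark}
\newcommand{\CC}{\mathbb C}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\TT}{\mathbb T}
\newcommand{\fM}{\mathfrak M}
\newcommand{\fg}{\mathfrak g}
\newcommand{\ve}{\varepsilon}
\newcommand{\MC}{\operatorname{MC}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Ker}{\operatorname{Ker}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\SO}{\operatorname{SO}}
\newcommand{\Sp}{\operatorname{Sp}}
\newcommand{\grpO}{\operatorname{O}}

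\title[Rigid local systems for classical groups]
{Rigid local systems for classical groups, involutions on multiplicative quiver varieties, and double covers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Katz proved that irreducible rigid local systems on the punctured projective line arise from rank one by twists and middle convolutions. We prove the counterpart for orthogonal and symplectic groups, up to finitely many spectral types. These operations transform an irreducible rigid orthogonal or symplectic local system either into one of bounded rank, or into the pull-back or push-forward of a linearly rigid local system under a double cover. We also find conjugacy classes in $\grpO_{2m}$ for which the irreducible solutions of the Deligne--Simpson problem are counted by the representations of $m$ as a sum of two squares.
\end{abstract}
\maketitle

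\section{Introduction}

In 1996, Katz \cite{K96} classified the irreducible rigid local systems on the punctured projective line. All of them are obtained from rank one by two invertible operations: twisting by a local system of rank one, and middle convolution. We call two irreducible local systems \emph{Katz equivalent} if a chain of these operations connects them. Crawley-Boevey and Shaw \cite{CBS} later recognized middle convolution as a reflection functor for a star-shaped quiver. This led to the solution of the Deligne--Simpson problem for $\GL_n$ \cite{CBS,CBH,Shu}.

Rigidity makes sense for any structure group $G$: one requires $H^1(\PP^1,j_*\fg)=0$ for the adjoint local system $\fg$. For $G=\grpO_n$ or $\Sp_n$ this is much weaker than rigidity for $\GL_n$, which we call \emph{linear} rigidity. Our subject is the problem of extending Katz's classification to these groups. We first review what was known.

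In small rank there are explicit answers. Bogner and Reiter \cite{BR} constructed the rigid $\Sp_4$-local systems by convolutions, tensor operations and rational pull-backs. Dettweiler and Reiter \cite{DR11} classified the orthogonally rigid local systems of rank seven with monodromy group $G_2$. For general $G$, F\ae rgeman \cite{F} showed by the geometric Langlands correspondence that rigid local systems are motivic, but this gives no classification.

In 2024, Simpson \cite{S24} introduced convolutions with self-dual kernels of rank two. For three punctures and non-rigid local systems, he showed that they lower the rank below a bound depending only on the dimension $d$ of the moduli space. Lennen \cite{Le} improved the bound to $9d+54$ for $d>2$. The model for these results is Oshima's finiteness theorem for $\GL_n$ \cite{O}. They do not cover the rigid case $d=0$, where we will see that no such bound exists.

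We prove that there is an absolute constant $N$ with the following property. Every irreducible rigid orthogonal or symplectic local system, with any number of punctures and any local monodromy, is Katz equivalent to
\begin{enumerate}
\item a rigid orthogonal or symplectic local system of rank at most $N$, or
\item $\pi^*U$ or $\pi_*U$, where $\pi\colon\PP^1\to\PP^1$ has degree two and $U$ is irreducible and linearly rigid.
\end{enumerate}
See Theorem~\ref{thm:main}. By Katz's theorem, $U$ comes from rank one. So one double cover is all that must be added to Katz's operations, apart from finitely many spectral types. We do not classify this finite remainder, and we do not compute $N$.

The method comes from Nakajima's paper \cite{N} on the $\sigma$-quiver varieties of Li \cite{Li}. There, orthogonal and symplectic instantons on ALE spaces are the fixed points of an involution composed of the transpose, a diagram automorphism, and the reflection functor for the longest element of a finite Weyl group. It is observed in \cite[\S6]{N} that this involution is trivial in a rank two example because $\Sp_2=\SL_2$, and that $\SO_2$-instantons are isolated fixed points.

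Our quivers are not of finite type, but the stabilizer of the dimension vector is a finite Weyl group. Its longest element defines an involution $\sigma'$ by the same recipe. A rigid local system is an isolated fixed point of another involution $\sigma$, the ordinary duality. When its rank is large and cannot be lowered, we show that $\sigma'$ is the identity. Hence it is also an isolated fixed point of $\sigma\sigma'$, in which the two transposes cancel. This symmetry produces the double cover.

Two further results come out of the proof. Simpson's finiteness theorem holds for every $d>0$ and any number of punctures (Corollary~\ref{cor:finite}). And the Deligne--Simpson problem for classical groups, raised in \cite[\S6]{H} and \cite[\S1]{Le}, has an arithmetic answer in one of the families. See Theorem~\ref{thm:squares}, which also shows that (2) cannot be omitted.

In \S\ref{sec:quiver} we recall multiplicative quiver varieties and the Weyl group action on them. In \S\ref{sec:minimal} we adapt Simpson's reduction to any number of punctures. In \S\ref{sec:types} we list the spectral types of large rank that survive it; for three punctures this analysis overlaps with \cite{S24,Le}. In \S\ref{sec:second} we show that $\sigma'$ is trivial, and in \S\ref{sec:class} we deduce the classification. The example occupies \S\ref{sec:squares}.

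\subsection*{Convention}
Local systems are complex and live on $\PP^1\setminus S$, where $S=\{x_1,\dots,x_k\}$. The inclusion into $\PP^1$ is $j$, the rank is $n$, and the local monodromies are $A_1,\dots,A_k$. \emph{Irreducible} always refers to the linear representation. An irreducible self-dual local system is orthogonal ($\ve=1$) or symplectic ($\ve=-1$). A \emph{sign character} is a local system of rank one with monodromy in $\{\pm1\}$. Points with scalar monodromy are twisted away.

\section{Multiplicative quiver varieties}\label{sec:quiver}

\subsection{Spectral types}

The nonzero numbers $\dim\Ker(A-\xi)^r-\dim\Ker(A-\xi)^{r-1}$ are called the heights of the \emph{columns} of $A$ with eigenvalue $\xi$. List all columns of $A_i$ by decreasing height $\mu_{i1}\ge\dots\ge\mu_{ir_i}$, and let $\xi_{ij}$ be their eigenvalues. These $k$ partitions of $n$ form the \emph{spectral type}, and $\xi=(\xi_{ij})$ is a \emph{marking}. Together they determine the conjugacy classes of the $A_i$.

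Let $Q$ be the star-shaped quiver with center $0$ and leg vertices $[i,j]$, $1\le j<r_i$. Denote its root lattice by $\Gamma$, its simple roots by $e_v$, and its Weyl group by $W$. The spectral type is encoded by $\alpha\in\Gamma$, where $\alpha_0=n$ and $\alpha_{ij}=n-\mu_{i1}-\dots-\mu_{ij}$. Put $m_i=\mu_{i1}$. Then
\[
(\alpha,\alpha)=\sum_{i,j}\mu_{ij}^2-(k-2)n^2=\chi(j_*\End V),\qquad
\Delta:=-(\alpha,e_0)=(k-2)n-\sum_i m_i,
\]
and $-(\alpha,e_{ij})=\mu_{ij}-\mu_{i,j+1}$. So $\alpha$ lies in the fundamental region exactly when $\Delta\ge0$. We write $p(\beta)=1-\frac12(\beta,\beta)$.

Set $q_0=\prod_i\xi_{i1}$, $q_{ij}=\xi_{i,j+1}/\xi_{ij}$ and $q^\beta=\prod_vq_v^{\beta_v}$. Two markings have the same $q$ if and only if they differ by a twist. Thus the moduli space $\fM_q$ of irreducible local systems with given $\alpha$ and $\xi$ depends only on $q$. It is the moduli space of simple modules of dimension $\alpha$ over a multiplicative preprojective algebra \cite[Lemma~8.3]{CBS}. These spaces are the fibers of a smooth morphism
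\[
\fM\to\TT=\{q\mid q^\alpha=1\}
\]
of relative dimension $2p(\alpha)$. See \cite[Th.~1.10]{CBS} and its proof.

\begin{Fact}[\cite{CBS,CBH,Shu}]\label{fact:DS}
Let $q\in\TT$. Then $\fM_q\ne\emptyset$ if and only if $\alpha$ is a positive root and $p(\alpha)>\sum p(\beta_j)$ for every decomposition of $\alpha$ into two or more positive roots $\beta_j$ with $q^{\beta_j}=1$.
\end{Fact}

\subsection{Middle convolution}

Let $V$ be irreducible of rank $n\ge2$. At each $x_i$ choose a number $\xi_i\in\CC^\times$ and the tallest column with this eigenvalue. Let $\mu_i$ be its height, possibly $0$. Put $\lambda=\prod\xi_i$ and $b=\sum\mu_i-(k-2)n$.

\begin{Fact}[\cite{K96,DR00,S09,CBS}]\label{fact:MC}
If $\lambda=1$, then $b\le0$. If $\lambda\neq1$, put $x_k=\infty$ and twist so that $\xi_i=1$ for $i<k$. Then $\MC_\lambda(V)$ is irreducible of rank $n-b$, and up to a twist it is independent of the point chosen as $\infty$.

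The chosen columns get heights $\mu_i-b$, and the others keep their heights. At finite points the chosen column keeps the eigenvalue $1$, and the other eigenvalues are multiplied by $\lambda$. At $\infty$ the chosen column gets $\lambda^{-1}$, and the other eigenvalues are divided by $\lambda$.

This gives an isomorphism of moduli spaces. Moreover $\MC_\lambda\MC_{\lambda'}=\MC_{\lambda\lambda'}$ and $\MC_\lambda(V)^*=\MC_{\lambda^{-1}}(V^*)$.
\end{Fact}

The first assertion is Scott's inequality. Up to reordering columns, $\MC_\lambda$ acts on $(\alpha,q)$ by the reflection $s_0$.

\subsection{Reflections, transpose and diagram automorphisms}

Suppose that $\alpha$ is indivisible and in the fundamental region. Suppose also that
\[
J=\{v\mid(\alpha,e_v)=0\}
\]
is of finite type, with Weyl group $W_J$. Let $\tau$ be the identity, or a M\"obius involution that permutes $S$ and preserves $\alpha$. It acts on $Q$, and on $\fM$ by pull-back. The \emph{transpose} is $t(\xi,V)=(\xi^{-1},V^*)$.

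\begin{Proposition}\label{prop:action}
The group $(W_J\rtimes\langle\tau\rangle)\times\langle t\rangle$ acts on $\fM$, compatibly with its action on $\TT$. The subgroup $W_J$ preserves Katz equivalence classes. If $\beta$ is a root of $J$ with $q^\beta=1$, then $s_\beta$ is the identity on $\fM_q$.
\end{Proposition}

\begin{proof}
For $[i,j]\in J$, let $s_{ij}$ exchange $\xi_{ij}$ and $\xi_{i,j+1}$, keeping $V$. This is the identity when $q_{ij}=1$.

If $0\in J$, let $s_0$ be the middle convolution for the columns $\mu_{i1}$, defined for $q_0\ne1$. On a module $X$ it is the functor of \cite[\S4]{CBS}. In the notation used there, $X_0$ is replaced by the kernel of $\sum\ell_iX_{a_i}\colon\bigoplus X_{[i,1]}\to X_0$. The new arrows are the projections and the maps $\phi_i$, whose formulas are regular in $q_0\in\CC^\times$. The map $\sum\ell_iX_{a_i}$ is onto when $X$ is simple, so the construction extends regularly to $q_0=1$. At $q_0=1$ the injection $\iota=\bigoplus X_{a_i^*}$ identifies $X_0$ with the kernel, because $(\alpha,e_0)=0$, and $\phi_i=\iota X_{a_i}$. Hence $s_0$ is the identity there.

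It suffices to check the relations on the dense open set where $q^\beta\ne1$ for all roots $\beta$ of $J$. Those not involving $s_0$ are clear. By Fact~\ref{fact:MC}, $s_0$ is an involution commuting with $t$, $\tau$ and the $s_{ij}$ with $j\ge2$. Now put $x_i=\infty$ and normalize the twist as in Fact~\ref{fact:MC}. Then $s_0s_{i1}s_0$ and $s_{i1}s_0s_{i1}$ give the same marking, and the local systems $\MC_{\xi_{i2}/\xi_{i1}}\MC_{\xi_{i1}}(V)$ and $\MC_{\xi_{i2}}(V)$. These are isomorphic.

The last assertion follows by conjugating $\beta$ to a simple root.
\end{proof}

\section{Minimal self-dual local systems}\label{sec:minimal}

\subsection{Dimension of the fixed point set}

Let $V$ be irreducible and self-dual. Its adjoint local system $\fg$ is $\bigwedge^2V$ if $\ve=1$, and $S^2V$ if $\ve=-1$. Put $d=d(V)=\dim H^1(\PP^1,j_*\fg)$. Duality is an involution of $\fM_q$, and $d$ is the dimension of its fixed point set at $V$. In particular, $V$ is rigid if and only if it is an isolated fixed point.

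We attach signs to the columns of $A_i$. Those with eigenvalue $1$ get $+,-,+,\dots$ in decreasing order of height, and so do those with eigenvalue $-1$. For $\xi\neq\pm1$, the columns of $\xi$ and $\xi^{-1}$ have the same heights. We give $+$ to those of one eigenvalue and $-$ to those of the other. Let $N_i(h)$ be the sum of the signs of the columns of height $\ge h$. Then
\begin{equation}\label{eq:N}
N_i(h)\in\{0,1,2\}\qquad\text{for all }h\ge1.
\end{equation}
The sum $o_i=\sum_hN_i(h)$ counts the Jordan blocks of odd size with eigenvalue $\pm1$. The invariants of $A_i$ in $\bigwedge^2V$ and $S^2V$ have dimensions $\frac12(\sum_j\mu_{ij}^2\mp o_i)$. Taking the Euler characteristic, we get
\begin{equation}\label{eq:d}
2d=-(\alpha,\alpha)-\ve\Bigl((k-2)n-\sum_io_i\Bigr).
\end{equation}
A \emph{signed type} is a spectral type together with $\ve$ and signs on its columns satisfying \eqref{eq:N}. We define its $d$ by \eqref{eq:d}.

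For $h\le m_i$ put $c_i(h)=\ve(N_i(h)-1)$. It is $\pm1$ if the number of columns of height $\ge h$ is even, and $0$ otherwise. With $B_i=\sum_j\mu_{ij}(m_i-\mu_{ij})\geq0$, formula \eqref{eq:d} becomes
\begin{equation}\label{eq:rows}
2d=(n-\ve)\Delta+\sum_i\Bigl(B_i+\sum_{h=1}^{m_i}c_i(h)\Bigr).
\end{equation}
For an actual local system, the product of the eigenvalues of the columns of height $\ge h$ is $\pm1$, and
\begin{equation}\label{eq:prod}
\text{this product equals }-\ve c_i(h)\text{ when }c_i(h)\ne0.
\end{equation}

\subsection{Self-dual convolutions}

The two lemmas in this section follow Simpson's treatment of three punctures \cite{S24}, as summarized in \cite[\S2.2]{Le}.

Let $a_i$ be the largest height of a column of $A_i$ with eigenvalue $\pm1$. A \emph{dual pair} at $x_i$ consists either of the tallest columns of two eigenvalues $\xi,\xi^{-1}\ne\pm1$, or of the two tallest among the columns with eigenvalues $\pm1$. Missing columns have height $0$. We call $V$ \emph{minimal} if $n\ge3$ and
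\begin{enumerate}
\item[(a)] $\sum_ia_i\le(k-2)n$;
\item[(b)] $\mu+\mu'+\nu+\nu'+2\sum_{l\ne i,j}a_l\le2(k-2)n$ whenever $i\ne j$, $(\mu,\mu')$ is a dual pair at $x_i$ with eigenvalues $\ne\pm1$, and $(\nu,\nu')$ is a dual pair at $x_j$.
\end{enumerate}

\begin{Lemma}\label{lem:reduce}
Every irreducible self-dual local system is Katz equivalent to a self-dual one with the same $d$, which is minimal or has rank at most $2$.
\end{Lemma}

\begin{proof}
Let $n\ge3$. If (a) or (b) fails, we lower the rank by an isomorphism of moduli spaces that commutes with duality. Such an isomorphism preserves $d$.

If (a) fails, the columns $a_i$ have $\lambda=-1$ by Scott's inequality. We use a sign character and $\MC_{-1}$.

Suppose (b) fails. Put $x_i=0$, $x_j=\infty$, and twist by a sign character so that the columns $a_l$ have eigenvalue $1$. Let $\eta,\eta'$ and $\zeta,\zeta'$ be the eigenvalues of the two pairs. If some product of one of $\eta,\eta'$ with one of $\zeta,\zeta'$ were $1$, then $\{\zeta,\zeta'\}=\{\eta,\eta^{-1}\}$, and (b) would follow from Scott's inequality. So none of these products is $1$.

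Let $H_{\eta,\zeta}$ be the local system of rank one with monodromies $\zeta^{-1}$, $\eta\zeta$, $\eta^{-1}$ at $0$, $1$, $\infty$. Middle convolution with it on the group $\CC^\times$ is, up to a twist, the operation of Fact~\ref{fact:MC} for the columns $\mu$, $\nu$, $a_l$. The modified columns at $0$, $\infty$, $x_l$ get eigenvalues $\zeta^{-1}$, $\eta^{-1}$, $1$, and the other columns at $0,\infty$ keep theirs. Hence a second convolution, with $H_{\eta',\zeta'}$, uses $\mu'$, $\nu'$ and the modified $a_l$. The two steps together lower the rank by the amount by which (b) fails.

Middle convolution on $\CC^\times$ is associative and commutes with Verdier duality \cite[\S2.6]{K96}. So the composite is convolution with $H=H_{\eta,\zeta}*H_{\eta',\zeta'}$. This is an irreducible hypergeometric local system of rank two, determined by its eigenvalues at $0$ and $\infty$ \cite{K90}. It is therefore self-dual, and the composite commutes with duality. Finally, $V*H$ is not punctual, since otherwise $V$ would be hypergeometric of rank two.
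\end{proof}

\subsection{Passage to the fundamental region}

\begin{Lemma}\label{lem:overlap}
Let $V$ be minimal with $\Delta<0$. Then there is a signed type with $\Delta=0$, the same $d$, and rank at least $n/2$. Its dimension vector lies in $W\alpha$, and it has an odd number of tallest columns at every point.
\end{Lemma}

\begin{proof}
Choose a tallest column at each point, with eigenvalue $\xi_i$. Let $r$ be the number of $\xi_i\ne\pm1$. By (a) and (b), $r\ne0,2$.

Suppose $r\ge3$. The traces of $A$, $B$, $AB$ can be prescribed freely in $\SL_2$. Hence there is an $\SL_2$-local system $E$ whose local monodromies are conjugate to $\operatorname{diag}(\xi_i,\xi_i^{-1})$. As $n\ge3$, the sheaf $j_*(V\otimes E)$ has no $H^0$ or $H^2$. Its Euler characteristic is $-2\Delta>0$, a contradiction.

So $r=1$, say $\xi_1\ne\pm1$. Put $b=-\Delta$. Condition (a) gives $a_1\le m_1-b$. Let $l\ne1$, so that $m_l=a_l$. Condition (b) shows that the columns at $x_l$ with eigenvalue $\ne\pm1$ have height $\le a_l-b$. It also shows that the remaining ones, other than $a_l$, have height $\le a_l-2b$.

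Now shorten by $b$ each column $a_l$, and also the column of sign $-$ in the chosen dual pair at $x_1$. This is a reflection of $\alpha$, of rank $n-b\ge n/2$. The tallest heights become $m_1$ and $a_l-b$, so the new $\Delta$ is $0$. The inequalities above show that each tallest height occurs an odd number of times and that \eqref{eq:N} still holds. Each $o_l$ decreases by $b$ and $o_1$ increases by $b$. So both terms of \eqref{eq:d} are unchanged.
\end{proof}

\section{Spectral types of large rank}\label{sec:types}

In Table~\ref{table}, an exponent repeats a part, and $2\times$ repeats a partition. In rows 1--13 we put $\tau=1$. In rows 14--20, $\tau$ is the M\"obius involution exchanging $x_1,x_2$, which fixes $x_3$ if $k=3$ and exchanges $x_3,x_4$ if $k=4$.

\begin{table}[ht]
\small
\[
\begin{array}{r|l|l|l}
&\text{spectral type}&J&(\alpha,\alpha)\\\hline
1&3\times(m,m),\ (m,m-1,1)&D_4&2-2m\\
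2&(2m,2m),\ (m^4),\ (m^3,m-1,1)&E_7&2-2m\\
3&(3m,3m),\ (2m,2m,2m),\ (m^5,m-1,1)&E_8&2-2m\\\hline
4&3\times(m,m),\ (m-1,m-1,1,1)&A_1^5&4-4m\\
5&4\times(m,m),\ (2m-1,1)&A_1^4&2-4m\\
6&(2m,2m),\ (m^4),\ (m,m,m-1,m-1,1,1)&D_6A_1^2&4-4m\\
7&(2m+1,2m+1),\ (m+1,m+1,m,m),\ (m^4,1,1)&D_6A_1^2&2-4m\\
8&(3m,3m),\ (2m,2m,2m-1,1),\ (m^6)&D_8&2-4m\\
9&(3m-1,3m-1),\ ((2m-1)^3,1),\ (m^4,m-1,m-1)&E_7A_1&4-4m\\
10&(3m+1,3m+1),\ (2m+1,2m+1,2m),\ (m^6,1,1)&D_8A_1&2-4m\\
11&(3m,3m),\ (2m,2m,2m),\ (m^4,m-1,m-1,1,1)&E_7A_1^2&4-4m\\
12&(m,m),\ (m-1,m-1,1,1),\ (1^{2m})&D_{2m+2}A_1&4-2m\\
13&2\times(m,m),\ (2m-1,1),\ (1^{2m})&D_{2m+2}&2-2m\\\hline
14&2\times(m,m-1,1),\ 2\times(m,m)&A_3&4-4m\\
15&2\times(m,m,1),\ 2\times(m+1,m)&A_3&2-4m\\
16&2\times(m,m,1),\ (1^{2m+1})&D_{2m+3}&2-2m\\
17&2\times(m^4),\ (2m,2m-1,1)&A_7&2-4m\\
18&2\times(m^3,m-1),\ (2m-1,2m-1,1)&E_6&4-4m\\
19&2\times(m^4,1),\ (2m+1,2m)&A_7&2-4m\\
20&2\times(m^3,m-1,1),\ (2m,2m)&E_6&4-4m
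\end{array}
\]
\caption{The possible minimal types of large rank}\label{table}
\end{table}

A column in the table is \emph{long} if its height grows with $m$. Let $w_i$ be the number of long columns at $x_i$, with $w_i=\infty$ for the partition $(1^n)$. Let $c_i$ be the value of $c_i(h)$ when $h$ lies between the short and the long columns.

Rows 12, 13 and 16 are called \emph{dihedral}. In the other rows, the center and the vertices $[i,j]$ with $j<w_i$ form an affine diagram. We denote its minimal imaginary root by $\delta$. Thus $\delta_0=\max w_i$, and $\delta$ has $w_i$ columns of height $\delta_0/w_i$ at $x_i$.

\begin{Proposition}\label{prop:table}
For each $d\ge0$ there is a constant $N(d)$ with the following property. If $V$ is minimal with $d(V)=d$ and $n>N(d)$, then $d=0$ and the spectral type of $V$ is in Table~\ref{table}, with $m\ge4$. Moreover $c_i=-1$ whenever $w_i$ is even, except that in rows 1--3 there is exactly one point with $c_i=1$, and it has $w_i=\delta_0$.
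\end{Proposition}

\begin{proof}
Take a sequence of minimal local systems with fixed $d$ and $n\to\infty$. It is enough to prove the conclusion along a subsequence. If $\Delta<0$, we replace the signed type by that of Lemma~\ref{lem:overlap}. Every row of the table has a point with an even number of tallest columns. So once we reach the table, we will know that no replacement took place. Hence we work with signed types having $\Delta\ge0$, omitting points with a single column.

\emph{Step 1: the limiting shape.} At most $n-m_i$ of the $c_i(h)$ are nonzero, and $\sum(n-m_i)=2n+\Delta$. So \eqref{eq:rows} gives
\[
2d\ge(n-2)\Delta-2n+\sum B_i.
\]
Therefore $\Delta=O(1)$ and $\sum B_i=O(n)$. A point with $m_i\ge2n/3$ has $B_i\ge n/3$, and any other point has $n-m_i\ge n/3$. Thus $k$ is bounded. We may assume that $k$ and $\ve$ are constant and that each $m_i/n$ converges.

Suppose the limit is positive. For a column $\mu$ at $x_i$ put $y=\min(\mu,m_i-\mu)$. Since $B_i\ge\frac12m_i\sum y$, the sum $\sum y$ is bounded. Call the column long if $\mu>m_i/2$ and short otherwise. Let $w_i$ be the number of long columns. Let $y_i^+$ and $y_i^-$ be the sums of $y$ over the short and the long columns respectively. We may assume that all these bounded data, and the signs, are constant. Then
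\begin{equation}\label{eq:point}
n=w_im_i+y_i^+-y_i^-,\qquad
B_i+\sum_hc_i(h)=(y_i^++y_i^-+c_i)m_i-\sum_y(y^2\pm y).
\end{equation}
If the limit is $0$, put $w_i=\infty$. In the limit we get $\sum(1-1/w_i)=2$. So, apart from points with $w_i=1$, the $w_i$ are
\[
(\infty,\infty),\quad(2,2,\infty),\quad(2,2,2,2),\quad(3,3,3),\quad(2,4,4)\quad\text{or}\quad(2,3,6).
\]
Furthermore
\begin{equation}\label{eq:Delta}
\Delta=\sum_{w_i<\infty}\frac{y_i^+-y_i^-}{w_i}-\sum_{w_i=\infty}m_i.
\end{equation}

\emph{Step 2: some $w_i$ is infinite.} By \eqref{eq:Delta}, $m_i$ is bounded at such points. Divide \eqref{eq:rows} by $n$, and use \eqref{eq:point} and \eqref{eq:Delta}. In the limit,
\[
0\ge2\Delta+\sum_{w_i=\infty}m_i+\sum_{w_i<\infty}\frac{2y_i^-+c_i}{w_i}.
\]
This excludes $(\infty,\infty)$. For $(2,2,\infty)$ it forces $\Delta=0$, all $y_i^-=0$, $c_1=c_2=-1$ and $m_3=1$. Then $\sum y_i^+/w_i=1$. The possibilities are rows 12, 13, 16 and the type $(m,m)$, $(m-1,m-1,2)$, $(1^{2m})$. By \eqref{eq:rows}, $2d$ is $-2\pm1\pm1$ in rows 12 and 13, it is $0$ in row 16, and it is $-3\pm1$ for the last type. So $d=0$, and the last type does not occur.

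\emph{Step 3: all $w_i$ are finite.} Now $2d$ is an affine function of $n$. Its slope $\sum(2y_i^++c_i)/w_i$ must vanish. Define the \emph{level}
\[
l=\delta_0\sum_i\frac{y_i^+}{w_i}=\delta_0\Bigl(\Delta+\sum_i\frac{y_i^-}{w_i}\Bigr).
\]
For $(3,3,3)$ all $c_i$ vanish, so $l=0$. In the other cases $\sum_{w_i\text{ even}}\delta_0/w_i=4$, so the vanishing of the slope means
\[
l=2-\sum_{c_i=1}\delta_0/w_i.
\]
This gives $l\le2$, and the assertion about the $c_i$ once the rows are identified. Since $-\ve\Delta\le\Delta$, the constant term of the affine function gives
\begin{equation}\label{eq:const}
2d\le\sum_i\frac{(y_i^+-y_i^-)(1-c_i-y_i^+-y_i^-)}{w_i}-\sum_y(y^2-y).
\end{equation}

If $l=0$, the signed type is $m\delta$. So the dimension vector of $V$ is $m\beta$ for an isotropic root $\beta$. Self-duality gives $q^\beta=\pm1$. For $m\geq3$ the decomposition $2\beta+(m-2)\beta$ contradicts Fact~\ref{fact:DS}.

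If $l=1$, then $\Delta=0$, one $y_i^+$ equals $1$, and one $y_j^-$ equals $1$, with $w_i=w_j=\delta_0$. The congruences $n\equiv y_i^+-y_i^-\pmod{w_i}$ force $i=j$. We obtain rows 1--3, and $d=0$ by \eqref{eq:const}.

Let $l=2$. In the first sum of \eqref{eq:const}, the terms with $w_i$ odd vanish, because $y_i^\pm\le1$ there. The other numerators are $y_i^+(2-y_i^+)-y_i^-(2-y_i^-)\le y_i^+$. So the first sum is at most $2/\delta_0\le1$. Hence $d=0$ and every nonzero $y$ equals $1$. It remains to impose the congruences.
\begin{itemize}
\item For $(2,2,2,2)$, either $y^+$ is $(1,1,0,0)$ or $(2,0,0,0)$, or there is a fifth point with $w_5=y_5^+=1$. Either $y^-$ is $1$ at two points, or $\Delta=1$. Parity leaves rows 14, 15, 4 and 5.
\item For $(2,4,4)$, each of $y^\pm$ is $(1,0,0)$, $(0,1,1)$, $(0,2,0)$ or $(0,0,2)$. Both are among the first two, giving rows 17--20, or both are among the last two, giving rows 6 and 7.
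\item For $(2,3,6)$, each of $y^\pm$ is $(0,1,0)$ or $(0,0,2)$. This gives rows 8--11.\qedhere
\end{itemize}
\end{proof}

Together with Lemma~\ref{lem:reduce}, and taking $N(d)\ge2$, this gives the following.

\begin{Corollary}\label{cor:finite}
Let $d>0$. Every irreducible self-dual local system with $d(V)=d$, on $\PP^1$ minus any number of points, is Katz equivalent to a self-dual one with the same $d$ and of rank at most $N(d)$.
\end{Corollary}

\section{A second involution}\label{sec:second}

Throughout this section $\alpha$ is in Table~\ref{table}, with $m\ge4$.

\subsection{Definition}

Let $w_0$ be the longest element of $W_J$. Inspection of the table shows that $-w_0$ acts on $J$ by $\tau$. Following \cite[\S3]{N}, we set
\[
g=w_0\tau,\qquad\sigma'=g\circ t.
\]
The involution $g$ is $-1$ on the span of $J$, so it commutes with $W_J$.

The rank of the lattice $\Lambda\subset\Gamma$ fixed by $g$ is the number of $\tau$-orbits of vertices outside $J$. This number is $1$ in the dihedral rows and $2$ in the others. In the dihedral rows $\Lambda=\ZZ\alpha$. In the others $\Lambda=\ZZ\alpha+\ZZ\delta$, because $\delta$ is indivisible and $\alpha$ has a coefficient $1$ outside the support of $\delta$.

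Put $\TT'=\TT$ in the dihedral rows. Otherwise put
\[
\TT'=\{q\in\TT\mid q^\delta=\kappa\},
\]
where $\kappa=-1$ in rows 1--3 and $\kappa=1$ in the remaining rows. Then $\TT'$ is a coset of the connected torus $\operatorname{Hom}(\Gamma/\Lambda,\CC^\times)$.

We choose a base point $q^\circ\in\TT'$. In rows 4--20 it is $q^\circ=1$. In rows 1--3 we have $\alpha=m\delta+e_\infty$, where $\infty$ is attached to an extending vertex $v$. There we put $q^\circ_v=-1$, $q^\circ_\infty=(-1)^m$, and $1$ elsewhere. In all cases $q^\circ$ is trivial on $J$ and is fixed by $\sigma'$. Since $g=-1$ on $\Gamma/\Lambda$, the involution $\sigma'$ fixes every point of $\TT'$.

\begin{Lemma}\label{lem:param}
If $V$ is as in Proposition~\ref{prop:table}, its parameter $q$ lies in $\TT'$.
\end{Lemma}

\begin{proof}
There is nothing to prove in the dihedral rows. Otherwise $q^\delta=\prod_iz_i^{\delta_0/w_i}$, where $z_i=\pm1$ is the product of the eigenvalues of the long columns at $x_i$. The exponent is even when $w_i$ is odd. When $w_i$ is even we have $z_i=-\ve c_i$ by \eqref{eq:prod}, and these exponents add up to $4$. The values of the $c_i$ now give $q^\delta=\kappa$.
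\end{proof}

\subsection{Irreducibility}

\begin{Lemma}\label{lem:p}
Let $\alpha=\beta_1+\dots+\beta_r$, where $r\ge2$ and the $\beta_j$ are nonzero with nonnegative coefficients. Then $\sum p(\beta_j)\le p(\alpha)$. Equality is possible only in rows 1--3, and only if some $\beta_j$ is $\delta$.
\end{Lemma}

\begin{proof}
In rows 4--20, $\alpha$ is in the fundamental region and is not of the form $m\delta$ or $m\delta+e_\infty$. Hence $(\beta,\alpha-\beta)\le-2$ for all $0<\beta<\alpha$, by \cite[Th.~5.6, 8.1]{CB01}. Therefore
\[
p(\alpha)-\sum p(\beta_j)=-\tfrac12\sum(\beta_j,\alpha-\beta_j)-(r-1)\ge1.
\]

In rows 1--3 we have $p(\alpha)=m$. Let $\beta_1=e_\infty+\gamma$, and let $v$ be the extending vertex next to $\infty$. Then $p(\beta_1)=\gamma_v-\frac12(\gamma,\gamma)\le\gamma_v$. For $j\geq2$, we have $p(\beta_j)=1$ if $\beta_j$ is a multiple of $\delta$, and $p(\beta_j)\le0$ otherwise. So each $p(\beta_j)$ is at most the coefficient of $\beta_j$ at $v$, and the sum is at most $m$. If equality holds and no $\beta_j$ is $\delta$, then $\gamma$ is a multiple of $\delta$ with $\gamma_v=m$. This contradicts $r\ge2$.
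\end{proof}

The next proof is Kac's argument for the fundamental region \cite{Kac}, applied to parabolic bundles as in \cite{So}. The count of nilpotent endomorphisms is the one used in \cite{Sch}.

\begin{Proposition}\label{prop:irr}
For $q\in\TT'$, the variety $\fM_q$ is nonempty and irreducible.
\end{Proposition}

\begin{proof}
It is nonempty by Fact~\ref{fact:DS} and Lemma~\ref{lem:p}.

Choose logarithms of the $\xi_{ij}$, equal for equal eigenvalues. The Riemann--Hilbert correspondence identifies $\fM_q$ analytically with an open part of the moduli of logarithmic connections $(E,\nabla)$ with these exponents. Here $E$ is a parabolic bundle of type $\alpha$ and fixed degree \cite{CB04}. As a stack, this open part is smooth of dimension $2p(\alpha)-1$.

We use the following facts; see \cite[\S\S2--3]{CBH}. Parabolic bundles are the torsion-free objects of a hereditary category of sheaves. Its Euler form satisfies $\langle E,E\rangle=1-p(\beta)$ for $E$ of type $\beta$. The connections on $E$, if there are any, form an affine space of dimension $\dim\operatorname{Ext}^1(E,E)$. A direct summand of a bundle with a connection has a connection, so its type $\beta$ satisfies $q^\beta=1$.

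The bundles with $\End E=\CC$ form an open part of the irreducible stack of parabolic bundles. The connections on them form an affine bundle over it, which is irreducible. So it suffices to show that no component lies over bundles with $\End E\ne\CC$. Since $\dim\operatorname{Ext}^1(E,E)=\dim\End E+p(\alpha)-1$, we must prove the following claim. The stack of pairs $(E,\varphi)$, where $E$ admits a connection and $\varphi$ is a nonscalar endomorphism, has dimension less than $p(\alpha)$.

First consider nilpotent $\varphi$ on bundles of any type, and let $\beta_j$ be the type of $\Ker\varphi^j/\Ker\varphi^{j-1}$. Such pairs form a stack of dimension at most $\sum(p(\beta_j)-1)$. To see this by induction, put $F=\Ker\varphi$ and fix the induced pair $(\bar E,\bar\varphi)$ on $\bar E=E/F$. The map $\varphi$ embeds $I=\Ker\bar\varphi$ into $F$. The choice of $F\supset I$ contributes $-\langle F/I,F\rangle$ to the dimension. What remains is an extension of $\bar E$ by $F$, whose restriction to $\bar\varphi(\bar E)\cong\bar E/I$ is identified with the push-out of $\bar E$ along $I\subset F$. This contributes $-\langle\operatorname{Coker}\bar\varphi,F\rangle=-\langle I,F\rangle$. The total is $-\langle F,F\rangle$, as required.

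For a general nonscalar $\varphi$, apply this to its generalized eigenbundles. We obtain a decomposition $\alpha=\beta_1+\dots+\beta_r$ with $r\ge2$. If there are $r'\le r$ eigenvalues, the dimension is at most $r'-r+\sum p(\beta_j)$. By Lemma~\ref{lem:p} this is less than $p(\alpha)$, unless $r'=r$, we are in rows 1--3, and some $\beta_j=\delta$. In that case $E$ has a direct summand of type $\delta$, which is impossible since $q^\delta=-1$.
\end{proof}

\subsection{An index computation}

\begin{Lemma}\label{lem:index}
Let $V$ be an irreducible local system of any spectral type $\alpha$.

\textup{(1)} Suppose all eigenvalues of the $A_i$ are $\pm1$, and $(\alpha,\alpha)+(k-2)n-\sum o_i>0$. Then $V^*\cong V$.

\textup{(2)} Let $\tau\neq1$ be a M\"obius involution preserving $S$. Suppose the monodromy at $\tau(x)$ is conjugate to the inverse of that at $x$, and is unipotent when $\tau(x)=x$. Let $o'$ be the total number of odd Jordan blocks at the two fixed points, a point outside $S$ contributing $n$. If $(\alpha,\alpha)+o'>0$, then $V^*\cong\tau^*V$.
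\end{Lemma}

\begin{proof}
(1) The expression is $2\chi(j_*\bigwedge^2V)$. So this sheaf has nonzero $H^0$ or $H^2$.

(2) The sheaf $\mathcal F=j_*(V\otimes\tau^*V)$ has Euler characteristic $(\alpha,\alpha)$. Exchanging the factors gives an involution of $\mathcal F$ covering $\tau$. Near a fixed point, write $\tau(z)=-z$ and $\nabla=d-X\,dz/z$ with $X$ constant and nilpotent. This frame identifies $\tau^*V$ with $V$. The stalk of $\mathcal F$ is the space of constant tensors killed by $X\otimes1+1\otimes X$, and the involution acts on it by the flip. Its trace is the number of odd Jordan blocks of $X$.

By the Lefschetz formula, the invariant part of $H^*(\mathcal F)$ has Euler characteristic $\frac12((\alpha,\alpha)+o')>0$. So $H^0(\mathcal F)$ or $H^2(\mathcal F)$ is nonzero. Either gives $V^*\cong\tau^*V$.
\end{proof}

\begin{Theorem}\label{thm:trivial}
The involution $\sigma'$ is the identity on $\fM_q$ for every $q\in\TT'$.
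\end{Theorem}

\begin{proof}
First let $q=q^\circ$, with $\xi_{i1}=1$ for all $i$. All eigenvalues are $\pm1$. The number $o_i$ is the alternating sum of the $i$th partition, except at the last point in rows 1--3, where it is $2m-2$. From the table we compute
\[
(\alpha,\alpha)+(k-2)n-\sum o_i=4\ \text{ in rows 1--13},\qquad
(\alpha,\alpha)+o'=4\ \text{ in rows 14--20}.
\]
By Lemma~\ref{lem:index}, $\tau t$ is the identity on $\fM_{q^\circ}$. So is $w_0$, by Proposition~\ref{prop:action}. Thus $\sigma'$ fixes this fiber pointwise.

The restriction $\fM'$ of $\fM$ to $\TT'$ is smooth over $\TT'$, with nonempty irreducible fibers. Hence $\fM'$ is smooth and irreducible. At a point of $\fM_{q^\circ}$, the involution $\sigma'$ acts trivially on the tangent spaces of the fiber and of the base. Having finite order, it acts trivially on the tangent space of $\fM'$. Therefore it is the identity on $\fM'$.
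\end{proof}

\section{Classification}\label{sec:class}

\begin{Theorem}\label{thm:main}
There is a constant $N$ with the following property. Let $V$ be an irreducible rigid orthogonal or symplectic local system on $\PP^1$ minus any finite set. Then $V$ is Katz equivalent to one of the following:
\begin{enumerate}
\item an irreducible rigid orthogonal or symplectic local system of rank at most $N$;
\item $\pi^*U$ or $\pi_*U$, where $\pi\colon\PP^1\to\PP^1$ has degree two and $U$ is an irreducible linearly rigid local system.
\end{enumerate}
\end{Theorem}

\begin{proof}
Take $N=N(0)\geq2$. By Lemma~\ref{lem:reduce} we may assume that $V$ is minimal of rank greater than $N$. So Proposition~\ref{prop:table} applies.

\emph{Step 1: cancelling the transposes.} The marking $\xi^{-1}$ differs from $\xi$ by an involution $\theta\in W_J$ that exchanges columns of equal height. Duality on $\fM_q$ is $\sigma=\theta t$, and $V$ is an isolated fixed point of it. By Lemma~\ref{lem:param} and Theorem~\ref{thm:trivial}, $\sigma'$ is the identity on $\fM_q$. Put $u=\sigma\sigma'=\theta g\in W_J\tau$. Since $g$ commutes with $\theta$, we have
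\begin{equation}\label{eq:star}
u^2=1,\qquad uq=q,\qquad V\text{ is an isolated fixed point of }u\text{ on }\fM_q.
\end{equation}

\emph{Step 2: a normal form.} We modify Richardson's normal form for involutions \cite{R}. By Proposition~\ref{prop:action}, two moves preserve \eqref{eq:star} and the Katz equivalence class of $V$. We may replace $(u,q,V)$ by $(wuw^{-1},wq,wV)$ for $w\in W_J$. And we may replace $u$ by $us_v$ if $v\in J$, $ue_v=-e_v$ and $q_v=1$. Use these moves to minimize the length of $u$, and put $K=\{v\in J\mid ue_v<0\}$.

If $v\in K$ and $ue_v\ne-e_v$, then $s_vus_v$ is shorter than $u$. So $ue_v=-e_v$ for all $v\in K$. Then $uq=q$ gives $q_v=\pm1$, and the second move excludes $q_v=1$. If $v,v'\in K$ were adjacent, conjugation by $s_v$ would preserve $u$ and change $q_{v'}$ to $1$, which is again excluded.

Thus $K$ has no edges, and $q_v=-1$ on $K$. With $s_K=\prod_{v\in K}s_v$, the element $s_Ku$ preserves the positive roots of $J$. Hence $u=s_K\tau$, and $\tau$ fixes $K$ pointwise. Evaluating $uq=q$ on the simple roots gives
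\begin{equation}\label{eq:parity}
q_{\tau v}=(-1)^{\#\{\text{neighbors of }v\text{ in }K\}}\,q_v\qquad\text{for }v\notin K.
\end{equation}
In particular, a $\tau$-fixed vertex outside $K$ has an even number of neighbors in $K$.

\emph{Step 3: the center is not in $K$.} Suppose $0\in K$. In rows 1--13, 19 and 20, some $\tau$-fixed leg consists of a single vertex, which contradicts \eqref{eq:parity}. In rows 17 and 18, \eqref{eq:parity} at $[3,1]$ forces $[3,2]\in K$, but this vertex is not in $J$.

In the remaining rows, put
\[
\gamma=e_{11}-e_{21}\ \text{ in row 14},\qquad
\gamma=(e_{11}+2e_{12})-(e_{21}+2e_{22})\ \text{ in rows 15, 16}.
\]
By \eqref{eq:parity}, $q^\gamma=-1$. But $\gamma$ is orthogonal to $J$, so $q^\gamma$ can be computed from the original self-dual local system. There $\xi_{i1}\xi_{i2}=-\ve c_i=\ve$ for $i=1,2$, by \eqref{eq:prod}. A column whose height occurs only once has eigenvalue $\pm1$. So $q_{i1}=\ve$ in row 14, and $q_{i1}q_{i2}^2=\xi_{i3}^2/(\xi_{i1}\xi_{i2})=\ve$ in rows 15 and 16. In both cases $q^\gamma=1$, a contradiction.

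It now follows from \eqref{eq:parity} that $K$ meets a leg either in the empty set or in $\{[i,1],[i,3],\dots,[i,r_i-1]\}$, with $r_i$ even. Also, the set $I$ of legs meeting $K$ has even cardinality.

\emph{Step 4: the case $\tau\ne1$.} At most one leg is fixed by $\tau$, so $I=\emptyset$ and $u=\tau$. Since $q$ is $\tau$-invariant, we can twist $V$ so that its marking is $\tau$-invariant. Then $u$ acts on $\fM_q$ by $\tau^*$, and $\tau^*V\cong V$. As $V$ is irreducible, this isomorphism can be scaled to an equivariant structure. So $V=\pi^*U$, where $\pi$ is the quotient by $\tau$ and $U$ is irreducible.

Deformations of $U$ with fixed local monodromy pull back to fixed points of $u$, and pull-back is at most two-to-one. Since $V$ is an isolated fixed point, $U$ is linearly rigid.

\emph{Step 5: the case $\tau=1$.} We have $I\ne\emptyset$, because otherwise $u=1$, while $\dim\fM_q=2p(\alpha)>0$. For $i\in I$ we have $\xi_{i,2j}=-\xi_{i,2j-1}$, and $u$ exchanges these eigenvalues. So $u$ acts on $\fM_q$ as the twist by the sign character $\chi$ ramified exactly at the $x_i$ with $i\in I$. Hence $V\cong V\otimes\chi$, and $V=\pi_*U$ for the double cover $\pi\colon C\to\PP^1$ defined by $\chi$, with $U$ irreducible.

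Deformations of $U$ with fixed local monodromy push forward to fixed points of $u$, again at most two-to-one. So $U$ has no such deformations. If $C$ had positive genus, twisting by local systems of rank one on $C$ would provide some. Therefore $C=\PP^1$ and $U$ is linearly rigid.
\end{proof}

\begin{Remark}
(1) Only finitely many spectral types are left in Theorem~\ref{thm:main}(1). Indeed, rigidity says that the dimensions of the local conjugacy classes add up to $2\dim G$. This bounds $k$, except for $G=\grpO_2$. In that case $V$ is the push-forward of a local system of rank one, and falls under (2).

(2) Suppose we only assume that the monodromy of a rigid $V$ lies in no proper parabolic subgroup of $G$. Then $V$ is an orthogonal sum of irreducible local systems. Their adjoint local systems are summands of $\fg$, so they are rigid and the theorem applies to each of them.

(3) We do not claim that every row of Table~\ref{table} is realized by rigid local systems.
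\end{Remark}

\section{Example -- sums of two squares}\label{sec:squares}

We solve the Deligne--Simpson problem for a family in row 14. Let $m\ge2$ be even and $\xi\ne0,\pm1$. Let $C\subset\GL_{2m}$ be the unipotent class with Jordan blocks $(3,2^{m-2},1)$. Let $C'$ be the semisimple class with eigenvalues $\xi,\xi^{-1}$, each of multiplicity $m$. Both classes meet $\SO_{2m}$. Write $r_2(m)$ for the number of $(x,y)\in\ZZ^2$ with $x^2+y^2=m$.

\begin{Theorem}\label{thm:squares}
On $\PP^1$ minus four points, there are exactly $r_2(m)/2$ irreducible orthogonal local systems with local monodromies in $C,C,C',C'$. They are rigid, and none is Katz equivalent to a local system of smaller rank.
\end{Theorem}

\begin{proof}
A self-dual irreducible local system with these classes is orthogonal, since an odd Jordan block occurs with multiplicity one. By \eqref{eq:d} it has $d=0$. Its $\alpha$ lies in the fundamental region of any star-shaped quiver containing $Q$. Hence $w\alpha\ge\alpha$ for all $w$ in the Weyl group, and Katz's operations cannot lower the rank.

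Choose the coordinate so that $\tau(z)=-z$ and $\pi(z)=z^2$. Since $(\alpha,\alpha)+2n=4$, Lemma~\ref{lem:index}(2) gives $V^*\cong\tau^*V$ for every $V\in\fM_q$. So the self-dual points are exactly the fixed points of $\tau^*$, and these are isolated. As in Step 4 above, each of them is $\pi^*U$ with $U$ irreducible and linearly rigid.

The local monodromies of $U$ are $C$, $C'$, and involutions at $0$ and $\infty$. Let the eigenvalues $(1,-1)$ of these involutions have multiplicities $(m+x,m-x)$ and $(m+y,m-y)$. The dimension vector $\beta$ of $U$ satisfies
\[
(\beta,\beta)=2+2(x^2+y^2-m).
\]
So linear rigidity means $x^2+y^2=m$.

Conversely, let $x^2+y^2=m$. We show that $U$ exists, using Fact~\ref{fact:DS}. Its quiver is affine $D_4$, with an extra vertex $\infty$ attached to the outer vertex $a$ on the leg of $C$. We have $\beta=e_\infty+\gamma$ with $\gamma$ supported on the affine diagram, and $(\beta,\beta)=2$. Such a vector is obtained from $e_\infty$ by a translation in the affine Weyl group, so $\beta$ is a positive real root. As $m$ is even, $x\equiv y\pmod2$, and hence $q^\beta=1$. Also $q^\delta=1$.

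On the outer vertices, $q$ takes the values $1$ (at $a$), $-1$, $-1$ and $\xi^{\pm2}$. On affine roots with odd central coefficient it takes the values $\pm\xi^{\pm1}$. So the affine roots on which $q$ is trivial lie in $\ZZ\delta+\ZZ e_a$.

Suppose $\beta$ had a decomposition as in Fact~\ref{fact:DS}. The summands not involving $\infty$ would add up to a nonzero vector $h\delta+re_a$ with $h+r\ge0$. Since $(\beta,\delta)=(\beta,e_a)=-1$, the remaining summand would satisfy
\[
p(\beta-h\delta-re_a)=-(h+r)-r^2<0.
\]
This is impossible for a root. Hence $U$ exists, and it is unique by linear rigidity.

Let $\chi$ be the sign character ramified at $0$ and $\infty$. Twisting $U$ by $\chi$ changes $(x,y)$ to $(-x,-y)$. So $U\not\cong U\otimes\chi$, and $\pi^*U$ is irreducible. Two of these local systems have the same pull-back exactly when they are equal or differ by $\chi$. This gives the number $r_2(m)/2$.
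\end{proof}

\begin{Remark}
For every even $m$, these classes have irreducible solutions in $\GL_{2m}$, by Fact~\ref{fact:DS} and \cite[Th.~8.1]{CB01}. The expected dimension in $\grpO_{2m}$ is always $0$. Yet an irreducible orthogonal solution exists only when $m$ is a sum of two squares, and these $m$ form an infinite set of density zero. So the Deligne--Simpson problem for $\grpO_n$ is not decided by the criterion for $\GL_n$ together with dimension counts and congruence conditions. Since $r_2$ is unbounded, so is the number of rigid local systems sharing the same local monodromy at four points.
\end{Remark}

\end{document}
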